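\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\g}{\gamma}
\newcommand{\ii}{{\rm i}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\ind}[1]{{\bf 1}_{\{#1\}}}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\proof}{\par\medskip\noindent{\bf Proof\ }}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\nl}{\par\smallskip\noindent}

\title{The error of the averaging method\\ in generic multi--frequency systems}
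\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\small\tableofcontents}

\begin{abstract}
\noindent
\begin{itemize}
\item[(i)] Arnold's Problem 1972--10 in \cite{AP} asks for the error of the averaging method in generic multi--frequency systems that pass through resonances. We give the following answer.

\nl
{\bf Theorem} {\sl Consider a generic real--analytic system
$$\dot I=\e f(I,\f)\,,\qquad \dot\f=\omega(I)+\e g(I,\f)$$
with at least three fast angles $\f$ and at least two slow variables $I$. Let $\rho\ge\sqrt\e$ be small. The set of initial data for which $I$ moves a distance $\rho$ away from the averaged solution, within a time $T/\e$, has measure bounded above and below by constant multiples of $\e/\rho^2+\sqrt\e$.}

\nl
To our knowledge, the best previous upper bound was Neishtadt's $\sqrt\e/\rho$, of 1976.

\item[(ii)] ``Generic'' refers to explicit conditions, given in \S\ref{sec1}. They hold for almost every member of a fixed finite--dimensional family of perturbations of any system (Proposition~\ref{generic}, proved in Appendix~\ref{appA}).

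\item[(iii)] The upper bound carries over to averaging theory the idea with which Biasco and Chierchia \cite{BC} improved the measure estimates of KAM theory. All simple resonances up to a logarithmic order are treated as pendula, uniformly and up to the separatrices, so that only double resonances are lost. What we need is collected in the ``Passage Theorem'' of \S\ref{sec4}, proved in \S\ref{sec5} and \S\ref{sec6}.

\item[(iv)] The lower bound (\S\ref{sec7}) comes from the tangencies between averaged trajectories and resonant surfaces, which generic systems with three or more frequencies cannot avoid.
\end{itemize}
\end{abstract}

\section{Non--degenerate systems and Main Theorem}\label{sec1}

Let $n,m\ge2$, let $D\subseteq\R^n$ be open and let $\T^m=\R^m/2\pi\Z^m$. On $D\times\T^m$ we study the system
\begin{equation}\label{sys}
\dot I=\e f(I,\f)+\e^2g_1(I,\f,\e)\,,\qquad \dot\f=\omega(I)+\e g_2(I,\f,\e)\,,
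\end{equation}
where $\omega$ and $f$ are real--analytic and $g_1,g_2$ are $C^1$ on $D\times\T^m\times[0,1]$. No Hamiltonian structure is assumed. Write $f=\sum_{l\in\Z^m}f_l(I)e^{\ii l\cdot\f}$ and $F:=f_0$. The {\sl averaged solution} $J(\tau,I_0)$ is defined by $dJ/d\tau=F(J)$, $J(0)=I_0$.

Fix a closed ball $B\subset D$ and $T>0$ such that $J(\tau,I_0)$ exists for $0\le\tau\le T$ and $I_0\in B$. The set to be estimated is\footnote{Solutions that cease to exist within time $T/\e$ are also counted in $\cE(\e,\rho)$.}
$$
\cE(\e,\rho):=\big\{(I_0,\f_0)\in B\times\T^m:\ |I(t)-J(\e t,I_0)|\ge\rho\ \text{ for some } t\in[0,T/\e]\big\}\,.
$$

For integer vectors $|\cdot|$ is the 1--norm; otherwise it is the Euclidean norm. Let $\cG$ be the set of $k\in\Z^m$ with $\gcd(k_1,\dots,k_m)=1$; note that $\cG=-\cG$. For $k\in\Z^m\setminus\{0\}$ set
\begin{equation}\label{xL}
x_k:=k\cdot\omega\,,\qquad L_k:=F\cdot\nabla x_k\,,\qquad f^k(I,\g):=\sum_{j\in\Z}f_{jk}(I)e^{\ii j\g}\,.
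\end{equation}
Thus $\{x_k=0\}$ is a resonant surface, and $L_k$ is the rate at which the averaged motion crosses it. We also need the vector
\begin{equation}\label{dk}
d_k(I):=\sum_{j\ge1}\frac2j\,{\rm Im}\Big(\big(\nabla x_k\cdot\overline{f_{jk}}\big)f_{jk}\Big)\in\R^n\,,
\end{equation}
which will turn out to measure the drift caused by the resonance.

A smooth map $\Phi:D\to\R^d$ is called {\sl $\delta$--regular} on $\cK\subset D$ if
$$
|\Phi(I)|+|\nabla(\xi\cdot\Phi)(I)|\ge\delta\qquad\text{for all } I\in\cK\text{ and all unit vectors }\xi\in\R^d\,.
$$
This says, quantitatively, that $0$ is a regular value. The case $d>n$ is allowed.

\begin{definition}\label{nondeg}{\bf (Non--degenerate systems)}
The pair $(\omega,f)$ is non--degenerate if for every compact $\cK\subset D$ there are $c,a>0$ such that, for all linearly independent $k,l\in\Z^m$, the following holds on $\cK$:

\nl
{\rm(N1)} $x_k$ is $c|k|^{-a}$--regular and $(x_k,x_l)$ is $c(|k|+|l|)^{-a}$--regular;

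\nl
{\rm(N2)} $(x_k,L_k)$ is $c|k|^{-a}$--regular and $(x_k,x_l,L_k)$ is $c(|k|+|l|)^{-a}$--regular.

\nl
The pair has an effective tangency in $B$ if

\nl
{\rm(T)} there are $k\in\cG$ and an interior point $I_*$ of $B$ such that
$$
x_k(I_*)=L_k(I_*)=0\,,\qquad \min_\g\,\nabla L_k(I_*)\cdot f^k(I_*,\g)>0\,,\qquad d_k(I_*)\ne0\,.
$$
\end{definition}

For example, let $I=(\omega,\nu)\in\R^m\times\R^m$ and $f=(\nu+e_1\cos\f_1+e_2\sin\f_1,\ e_1)$. Then $x_k=k\cdot\omega$ and $L_k=k\cdot\nu$, so (N1) and (N2) hold. Condition (T) holds with $k=e_1$ and $I_*=0$, since $d_k=(-e_2/2,0)$. Any harmonics with $l\notin\Z e_1$ may be added.

To see that these conditions are typical, let $\cG_+$ consist of the $k\in\cG$ whose first non--zero entry is positive, and consider the family
\begin{equation}\label{family}
\omega+\varpi\,,\qquad f^{\eta,\zeta}:=f+\eta(I)+{\rm Re}\Big(\zeta\sum_{k\in\cG_+}e^{-|k|^2}e^{\ii k\cdot\f}\Big)\,.
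\end{equation}
The parameters are the affine maps $\varpi:\R^n\to\R^m$ and $\eta:\R^n\to\R^n$, and the vector $\zeta\in\mathbb C^n$. Consider also the rank condition

\nl
(R) at some interior point of $B$, the span of $\omega,\partial_1\omega,\dots,\partial_n\omega$ has dimension at least $3$.

\begin{proposition}\label{generic}
Let $\omega$ and $f$ be arbitrary real--analytic maps.

\nl
{\rm(i)} For almost every $\varpi$, the map $\omega+\varpi$ satisfies {\rm(N1)} and, if $m\ge3$, also {\rm(R)}. The same is true of every submersion $\omega$.

\nl
{\rm(ii)} If $\omega$ satisfies {\rm(N1)}, then $(\omega,f^{\eta,\zeta})$ satisfies {\rm(N2)} for almost every $(\eta,\zeta)$.

\nl
{\rm(iii)} If $\omega$ satisfies {\rm(R)}, then $(\omega,f^{\eta,\zeta})$ satisfies {\rm(T)} for almost every $(\eta,\zeta)$.
\end{proposition}

So, for $m\ge3$, non--degenerate pairs with an effective tangency are prevalent in the sense of \cite{HSY}. This is the meaning of ``generic'' here; we do not claim that they form an open set.

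\begin{theorem}\label{main}
Let $(\omega,f)$ be non--degenerate. There are $\e_0,C>0$ such that
\begin{equation}\label{upper}
\meas\cE(\e,\rho)\le C\Big(\frac{\e}{\rho^2}+\sqrt\e\Big)\qquad\text{for all }\ 0<\e<\e_0\,,\ \rho>0\,.
\end{equation}
If, in addition, {\rm(T)} holds, there are $\e_1,\rho_1,c>0$ such that
\begin{equation}\label{lower}
\meas\cE(\e,\rho)\ge c\Big(\frac{\e}{\rho^2}+\sqrt\e\Big)\qquad\text{for all }\ 0<\e<\e_1\,,\ \sqrt\e\le\rho\le\rho_1\,.
\end{equation}
\end{theorem}

In other words, let $m\ge3$ and suppose that initial data of measure $\kappa$ may be discarded. For a generic system and $C'\sqrt\e\le\kappa\le c'$, the best possible error bound has order exactly $\sqrt{\e/\kappa}$. It is of order $\e^{1/4}$ for $\kappa=C'\sqrt\e$. For $\kappa<c\sqrt\e$ the error does not tend to zero.

\begin{remark}\rm
(i) Convergence in measure to the averaged solution goes back to Anosov \cite{An} and Kasuga \cite{Ka}. Neishtadt \cite{N76} proved that, when $\omega$ is a submersion, the mean error is $O(\sqrt\e)$. This gives $\meas\cE(\e,\rho)\le C\sqrt\e/\rho$, that is, an error $\sqrt\e/\kappa$ outside a set of measure $\kappa$. Bakhtin \cite{Ba} estimated the mean error when there are too few slow variables for a submersion. See \cite[\S6.1.9]{AKN} and \cite[Ch.~5, 6]{LM} for these results and for their optimality in the absence of genericity assumptions, and \cite{NO} for a recent account. By Proposition~\ref{generic}, for every analytic submersion $\omega$ and almost every perturbation, $\sqrt\e/\kappa$ can be replaced by $\sqrt{\e/\kappa}$ when $\kappa\ge C'\sqrt\e$.

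\nl
(ii) Sharp results were known for $m=2$, assuming that the frequency ratio changes at a non--zero rate in the averaged motion. After Arnold's first paper \cite{A65}, Neishtadt \cite{N75,N14} obtained the error $\sqrt\e|\log\e|$ outside a set of measure $O(\sqrt\e)$, under a Morse condition on the resonant pendula. For degenerate pendula Pronchatov \cite{Pr} found the error $\e^{\frac14+\frac1{2(l+1)}}$, where $l$ is the order of the degeneracy. In that setting resonant surfaces are disjoint and are crossed transversally. Both properties fail for $m\ge3$. The pendulum model of a resonance, and the use of phase volume to bound capture, come from this two--frequency theory.

\nl
(iii) In \cite{BC,BC2}, the analysis of simple resonances lowers the measure of the non--torus set from $\sqrt\e$ to $\e$, up to logarithms. Here it squares Neishtadt's bound, up to the term $\sqrt\e$. We do not use action--angle variables or a Morse condition, because our pendula carry a torque $L_k$, and as the torque varies degenerate equilibria necessarily occur.
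\end{remark}

\begin{remark}\label{conv}\rm
(Conventions.) Let $\cK_0$ be the compact set swept by the averaged solutions. Choose $\rho_0>0$ so that the closed $2\rho_0$--neighborhood $\cK$ of $\cK_0$ lies in $D$, and let $\cK_1$ be the closed $\rho_0$--neighborhood. We multiply $\omega,f,g_1,g_2$ by a smooth cut--off which has compact support in $D$ and equals $1$ near $\cK$. This does not change $\cE(\e,\rho)$ for $\rho\le\rho_0$, and it makes the flow complete on $\R^n\times\T^m$. We fix $\sigma>0$ such that
\begin{equation}\label{decay}
\|f_l\|_{C^3(\R^n)}\le Ce^{-4\sigma|l|}\,.
\end{equation}
The letters $C,c,b$ denote positive constants that do not depend on $\e$, on $k,l$, or on the parameters $\rho,\lambda,\delta$. The letter $A$ denotes quantities of the form $C|k|^b$. All of them may change from line to line. By $O(u)$ we mean a quantity of size at most $Cu$. Finally, $\e$ is always assumed small enough.
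\end{remark}

\section{Geometry of resonances and tangencies}\label{sec2}

Set
$$
\mu:=\sqrt\e\,,\qquad p_l:=x_l/\mu\,,\qquad K:=\log^2\e\,,\qquad \cG_K:=\{k\in\cG:\ |k|\le K\}\,.
$$
For $k\in\cG_K$, every quantity $A$ is bounded by a power of $|\log\e|$. For $\Lambda=\{0\}$, or $\Lambda=\Z k$ with $k\in\cG$, define the weight
\begin{equation}\label{beta}
\beta_\Lambda(I):=\mu+\sum_{l\in\Z^m\setminus\Lambda}\frac{e^{-\sigma|l|}}{1+p_l(I)^2}\,,\qquad\text{so that}\quad\mu\le\beta_\Lambda\le C\,.
\end{equation}
Along the resonance $k$, the weight $\beta_{\Z k}$ detects double resonances. We integrate against it, instead of removing a neighborhood of the double resonances as in \cite{BC}; this avoids logarithmic losses. We often use
\begin{equation}\label{peetre}
1+t^2\le2(1+s^2)\big(1+(t-s)^2\big)\,.
\end{equation}

\begin{lemma}\label{sublevel}
Let $\Phi=(\Phi_1,\dots,\Phi_d)$ be $\delta$--regular on $\cK$, with $C^2$--norm at most $M$ on a fixed neighborhood of $\cK$, where $\delta\le1\le M$. If $0<s_j\le\delta/2d$ for all $j$, then
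$$
\meas\{I\in\cK:\ |\Phi_j(I)|\le s_j\ \ \forall j\}\le C(M/\delta^2)^d\,s_1\cdots s_d\,.
$$
\end{lemma}
\proof
At a point $I_0$ of this set, $|\nabla(\xi\cdot\Phi)|\ge\delta/2$ for all unit $\xi$. In particular the set is empty if $d>n$. Let $\Pi$ be the orthogonal projection onto $\ker D\Phi(I_0)$. On the ball of radius $r_1=c\delta/M$ about $I_0$, the map $(\Phi,\frac\delta2\Pi)$ is injective and has Jacobian at least $(\delta/4)^n$. The part of our set in this ball thus has measure at most $C\delta^{-n}(\delta r_1)^{n-d}s_1\cdots s_d$. The set is covered by $Cr_1^{-n}$ such balls.
\qed

\begin{proposition}\label{measures}
Let $k,l$ be linearly independent and $s,s',s''>0$. For subsets of $\cK$,
\begin{align}
\meas\{|x_k|\le s\}&\le As\,,\label{m1}\\
\meas\{|x_k|\le s,\ |L_k|\le s''\}&\le As(s+s'')\,,\label{m2}\\
\meas\{|x_k|\le s,\ |x_l|\le s'\}&\le A|l|^bss'\,,\label{m3}\\
\meas\{|x_k|\le s,\ |x_l|\le s',\ |L_k|\le s''\}&\le A|l|^bss'(s+s'')\,.\label{m4}
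\end{align}
Consequently, for $k\in\cG$, $\beta=\beta_{\Z k}$ and $\lambda\ge\sqrt\mu$, with all integrals over subsets of $\cK$,
\begin{align}
&\int_{|x_k|\le s}\beta\le A\mu s\,,\qquad\quad \int_{|x_k|\le s,\,|L_k|\le s''}\beta\le A\mu s(s+s'')\,,\label{i1}\\
&\int\frac1{1+p_k^2}\le A\mu\,,\qquad\int\frac{\beta}{1+p_k^2}\le A\mu^2\,,\qquad\int_{|L_k|\le3\lambda}\frac1{1+p_k^2}\le A\mu\lambda\,.\label{i2}
\end{align}
\end{proposition}
\proof
We prove \eqref{m1}--\eqref{m4} in this order. Let $\delta\le1$ be the regularity constant of the map involved. If all the thresholds are at most $\delta/6$, apply Lemma~\ref{sublevel}. If one of them is larger, drop a constraint and use an earlier bound (or the volume of $\cK$), at the price of a factor $6/\delta$. In \eqref{m2} and \eqref{m4}, if $s$ or $s''$ is large, drop the constraint on $L_k$. In all other cases drop the constraint with the large threshold.

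For \eqref{i1} and \eqref{i2}, use $(1+p_l^2)^{-1}\le4\sum_{j\ge0}4^{-j}\ind{|x_l|\le2^j\mu}$, and the same bound for $k$, and then sum over $j$ and $l$. For the last integral this gives
$A\mu\sum_j2^{-j}\min\{1,2^j\mu+3\lambda\}\le A\mu(\sqrt\mu+\lambda)$, because $\min\{1,t\}\le\sqrt t$.
\qed

\subsubsection*{Charts along a simple resonance}

Let $P\ge1$ be the constant, independent of $k$ and $\e$, fixed in \eqref{alpha} below. Let $k\in\cG_K$. By (N1), $|\nabla x_k|\ge1/A$ wherever $|x_k|\le1/A$. At such points of $\cK_1$, apply the inverse function theorem to the map $(x_k,\Pi)$, as in the proof of Lemma~\ref{sublevel}. We obtain a number $r=1/A\le1$ and at most $A$ embeddings
$$
\Xi:[-r,r]\times2Q\to\cK\,,\qquad x_k(\Xi(x,y))=x\,,
$$
where $Q\subset\R^{n-1}$ is a cube of side $r$ and $2Q$ is its concentric double. The $C^2$--norms of $\Xi$ and $\Xi^{-1}$ are at most $A$. The sets $\Xi([-r,r]\times Q)$ cover $\cK_1\cap\{|x_k|\le r/2\}$, hence also $\cK_1\cap\{|p_k|\le P\}$.

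In a chart we use the coordinates $(p,y)$, with $x=\mu p$. A bar denotes restriction to the resonant surface: $\bar u(y):=u(\Xi(0,y))$. We set
$$
\beta^*(y):=\max_{|p|\le P}\beta_{\Z k}(\Xi(\mu p,y))\,.
$$

\begin{lemma}\label{slice}
For every $s>0$, on $2Q$,
$$
\meas\{|\bar L_k|\le s\}\le As\,,\qquad\int_{|\bar L_k|\le s}\beta^*dy\le A\mu s\,,\qquad\int\beta^*dy\le A\mu\,.
$$
\end{lemma}
\proof
Let $S=\{y:|\bar x_l|\le s',\,|\bar L_k|\le s\}$. For small $t>0$, the set $\Xi([-t,t]\times S)$ lies in $\{|x_k|\le t,\,|x_l|\le2s',\,|L_k|\le2s\}$. Divide \eqref{m4} by $t$ and let $t\to0$: this gives $\meas S\le A|l|^bs's$. The first claim follows from \eqref{m2} in the same way.

For $|p|\le P$ we have $|p_l-\bar p_l|\le A|l|$. So, by \eqref{peetre},
$\beta^*\le\mu+A\sum_{l\notin\Z k}|l|^2e^{-\sigma|l|}(1+\bar p_l^{\,2})^{-1}$.
The second claim now follows by dyadic summation, as above. The third is the case $s=\max|\bar L_k|\le A$.
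\qed

\section{Normal Forms}\label{sec3}

From now on the time is $\theta:=\mu t\in[0,T/\mu]$, and a prime on a function of time denotes $d/d\theta$. We regard $J$ as a function of $\theta$, so that $J'=\mu F(J)$.

A single averaging step suffices. As in the method of Kasuga and Neishtadt, the small divisors are regularized, so that the change of variables is defined everywhere.

\begin{lemma}\label{NF}{\bf (Normal Form Lemma)}
Let $\Lambda=\{0\}$, or $\Lambda=\Z k$ with $k\in\cG$, and let $f^\Lambda:=\sum_{l\in\Lambda}f_le^{\ii l\cdot\f}$. There is a smooth diffeomorphism $\Psi_\Lambda:(I,\f)\mapsto(\tilde I,\tilde\f)$ of $\R^n\times\T^m$, with Jacobian in $[1/2,2]$ and with $|\tilde I-I|\le C\mu$, such that along every solution of \eqref{sys}
\begin{equation}\label{nf}
\tilde I'=\mu f^\Lambda(\tilde I,\tilde\f)+O\big(\mu\beta_\Lambda(\tilde I)\big)\,,\qquad
\tilde\f'=\frac{\omega(\tilde I)}{\mu}+O\big(\beta_\Lambda(\tilde I)\big)\,.
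\end{equation}
The constants do not depend on $\Lambda$.
\end{lemma}
The proof is in Appendix~\ref{appB}.

The divergence of \eqref{sys} is $O(\e)$. Hence, for $0\le\theta\le T/\mu$,
\begin{equation}\label{jac}
(I_0,\f_0)\mapsto(\tilde I,\tilde\f)(\theta)\ \text{ is a diffeomorphism with Jacobian in }[c,C]\,.
\end{equation}
Let $\theta_*=\theta_*(I_0,\f_0)$ be the first time at which $|I-J|=\sqrt\mu$, or $T/\mu$ if there is no such time. Up to $\theta_*$ we have $|\tilde I-J|\le2\sqrt\mu$, so $\tilde I\in\cK_1$. By \eqref{jac}, for every measurable $u\ge0$,
\begin{equation}\label{liou}
\cI[u]:=\int_{B\times\T^m}\int_0^{\theta_*}u\big((\tilde I,\tilde\f)(\theta)\big)\,d\theta\,dI_0\,d\f_0\ \le\ \frac C\mu\int_{\cK_1\times\T^m}u\,.
\end{equation}

\subsection{The trivial lattice (reduction to resonant times)}

For $k\in\cG$, let $\tilde I^k(\theta)$ be the slow variable given by $\Psi_{\Z k}$. Define the {\sl resonant time}
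\begin{equation}\label{Wk}
W_k:=\int_0^{\theta_*}\frac{\ind{L_k\ge0}}{1+p_k^2}\big(\tilde I^k(\theta)\big)\,d\theta\,.
\end{equation}
The times at which $L_k\le0$ are accounted for by $W_{-k}$.

\begin{lemma}\label{reduction}
For all initial data in $B\times\T^m$,
$$
\max_{\theta\le\theta_*}|I-J|\le C_1\mu\Big(1+\sum_{k\in\cG_K}|k|^2e^{-\sigma|k|}W_k\Big)\,.
$$
\end{lemma}
\proof
Take $\Lambda=\{0\}$ in \eqref{nf}. By Gronwall's lemma, the left side is at most $C\mu\big(1+\int_0^{\theta_*}\beta_{\{0\}}(\tilde I)\,d\theta\big)$. Every $l\ne0$ equals $jk$ with $j\ge1$ and $k\in\cG$, and $|p_k(\tilde I)-p_k(\tilde I^k)|\le C|k|$. So \eqref{peetre} gives
$$
\beta_{\{0\}}(\tilde I)\le\mu+C\sum_{k\in\cG}\frac{|k|^2e^{-\sigma|k|}}{1+p_k(\tilde I^k)^2}\,.
$$
The terms with $|k|>K$ add up to less than $\mu$, and $\mu\theta_*\le T$.
\qed

\subsection{The lattice $\Z k$ (simple resonances)}

Fix $k\in\cG_K$ and drop the index: $x=x_k$, $p=p_k$, $L=L_k$, $\beta=\beta_{\Z k}$. Let $\g:=k\cdot\f$. Along an orbit, all functions of $(I,\f)$ are now evaluated at $(\tilde I,\tilde\f)=\Psi_{\Z k}(I,\f)$, unless another argument is shown. Set
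$$
G(I,\g):=\nabla x(I)\cdot f^k(I,\g)=L(I)+G^\circ(I,\g)\,,
$$
where $G^\circ$ has zero mean in $\g$. By \eqref{nf},
\begin{equation}\label{pend}
\g'=p+O(A\beta)\,,\qquad p'=G+O(A\beta)\,,\qquad|\tilde I'|\le C\mu\,.
\end{equation}
This is a perturbed pendulum with torque $L$. By \eqref{decay}, we can fix $C_0$ and $P\ge1$, both independent of $k$, so that
\begin{equation}\label{alpha}
\|G^\circ\|_{C^2}\le\alpha:=C_0e^{-2\sigma|k|}\,,\qquad P^2\ge8\pi C_0\,.
\end{equation}
If $u\ge0$ is supported in a chart and depends on $\f$ only through $\g$, then \eqref{liou} becomes
\begin{equation}\label{liou2}
\cI[u]\le A\int u\,dp\,dy\,d\g\,.
\end{equation}

\section{The pendulum structure at simple resonances}\label{sec4}

\subsection{Depth of the potential wells}

Define two non--negative functions, both $2\pi$--periodic in $\g$:
$$
v(I,\g):=\max_{0\le s\le2\pi}\Big(-\int_\g^{\g+s}G^\circ(I,u)\,du\Big)\,,\qquad
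w(I,\g):=\max_{0\le s\le2\pi}\Big(-\int_\g^{\g+s}G(I,u)\,du\Big)\,.
$$
For frozen $I$ with $L>0$, the set $\{p^2<2w\}$ is the region of oscillations of the pendulum $\g''=G$. The set $\{p^2<2v\}$ is the same region with the torque removed.

\begin{lemma}\label{depth}
{\rm(i)} $v=V-\min_\g V$, where $V=\int_0^\g G^\circ$. Moreover $v\le P^2/4$ and $|G^\circ|\le C\sqrt v$.

\nl
{\rm(ii)} If $L\ge0$, then $v-2\pi L\le w\le v$.

\nl
{\rm(iii)} If $L\ge0$ and $w>0$, then $\partial_\g w=G$.

\nl
{\rm(iv)} $G\ge-w/\mu-C\mu$.
\end{lemma}
\proof
(i) The first claim holds because $V$ is periodic. Also $v\le2\pi\alpha\le P^2/4$. A function $v\ge0$ on $\R$ with $|\partial_\g^2v|\le\alpha$ satisfies $(\partial_\g v)^2\le2\alpha v$ (Glaeser's inequality).

(ii) The two integrals differ by $sL$.

(iii) Let $U=-\int_0^\g G$. Since $U(\g+2\pi)\le U(\g)$, we have $w(\g)=\max_{[\g,\infty)}U-U(\g)$. As in Riesz's rising sun lemma, this maximum is locally constant where $w>0$.

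(iv) Take $s=\mu$ in the definition of $w$.
\qed

\subsection{The Passage Theorem}

By \eqref{liou} and \eqref{i2}, the integral of $W_k$ over the initial data is at most $A$. This is what underlies the bound $\sqrt\e/\rho$. The next theorem shows that, off a small set of captured orbits, $W_k$ behaves like a function in weak $L^2$.

\begin{theorem}[Passage through a simple resonance]\label{passage}
Let $k\in\cG_K$.

\nl
{\rm\bf Part I.} There is a set $\cC_k\subset B\times\T^m$ with
\begin{equation}\label{capt}
\meas\cC_k\le A\mu\,e^{-\sigma|k|}
\end{equation}
such that, for initial data outside $\cC_k$, at every time $\theta\le\theta_*$ at which $L\ge\sqrt\mu$,
\begin{equation}\label{free}
w\le\tfrac12p^2+A\mu|p|\,.
\end{equation}

\nl
{\rm\bf Part II.} There is a quantity $A_0\ge1$, of the form $C|k|^b$, with the following property. For every $\lambda\ge A_0\sqrt\mu$ there is a function $Y\ge0$ on $B\times\T^m$ such that
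\begin{equation}\label{weak}
\int Y\le A\lambda\,,\qquad\text{and}\qquad W_k\le\frac C\lambda+Y\quad\text{outside }\cC_k\,.
\end{equation}
\end{theorem}

\section{Proof of Part I of the Passage Theorem}\label{sec5}

We bound the flux through the boundary of the region of oscillations. This boundary can be very singular, but it is a graph of small variation. We work in one chart.

\subsection{The boundary of the region of oscillations}

Fix a smooth function $\ell:\R\to[-1,\infty)$ with $\ell(t)=t$ for $t\ge0$ and $\ell(t)=1$ for $t\le-1$. On $2Q\times\T$ define
$$
\hat w(y,\g):=\max_{0\le s\le2\pi}\Big(-\int_\g^{\g+s}\bar G^\circ(y,u)\,du-s\,\alpha\,\ell\big(\bar L(y)/\alpha\big)\Big)\,,\qquad h:=\sqrt{2\hat w}\,.
$$
The function $\hat w$ is Lipschitz. It equals $\bar w$ where $\bar L\ge0$, and it vanishes where $|\bar L|\ge\alpha$. Also $h^2\le8\pi\alpha\le P^2$. By Lemma~\ref{depth}(iii),
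\begin{equation}\label{hh}
h\,\partial_\g h=\bar G\qquad\text{where }\ h>0\ \text{ and }\ \bar L>0\,.
\end{equation}
We set the derivatives of $h$ equal to zero where $h=0$.

\begin{lemma}\label{varh}
For every $y$ one has $\int_\T|\partial_\g h|\,d\g\le C$. For every $\g$ one has $\int_{2Q}|\nabla_yh|\,dy\le A\sqrt\alpha$.
\end{lemma}
\proof
The functions under the maximum have second derivatives bounded by $C$ in $\g$ and by $A/\alpha$ in $y$. A maximum of convex functions is convex. So Lemma~\ref{variation} of Appendix~\ref{appC} applies to $\hat w$ on each coordinate line, with $M=C$ and $M=A/\alpha$ respectively. This gives the first claim at once. For the second, integrate over the other coordinates and use Lemma~\ref{slice}:
$$
\int_{2Q}|\partial_{y_j}h|\,dy\le\sqrt{A/\alpha}\ \meas\{|\bar L|\le\alpha\}+C\sqrt\alpha\le A\sqrt\alpha\,.
$$
\qed

\subsection{The flux estimate}

Let
\begin{equation}\label{ramp}
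\psi(t):=\max\{0,\min\{t-1,1\}\}\,,
\end{equation}
so that $\psi$ grows linearly from $0$ to $1$ on $[1,2]$. Let $\vartheta(y)\in[0,1]$ be a smooth cut--off, equal to $1$ on $Q$, supported in the interior of $2Q$, and with $|\nabla\vartheta|\le A$. For $0<\delta\le\mu$ set
$$
\chi_\delta:=\psi\Big(\frac{h-|p|}{\delta}\Big)\,\psi\Big(\frac{\bar L}{\delta}\Big)\,\vartheta(y)\,,
$$
extended by zero outside the chart. Replacing $h$ by $\max\{h,\delta\}$ does not change $\chi_\delta$, so $\chi_\delta$ is a Lipschitz function on phase space. By \eqref{jac} and Fubini's theorem, the chain rule applies to it at almost every time on almost every orbit. We claim that
\begin{equation}\label{flux}
\cI\big[|\chi_\delta'|\big]\le A\mu\sqrt\alpha\,,\qquad\text{uniformly in }\delta\,.
\end{equation}

On the support of $\chi_\delta$ we have $|p|\le h\le P$. There \eqref{pend} reads
$$
\g'=p+O(A\beta^*)\,,\qquad p'=\bar G+O(A\beta^*)\,,\qquad y'=O(A\mu)\,.
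$$
The derivative of the first factor of $\chi_\delta$ contributes only on the set where $\delta\le h-|p|\le2\delta$ and $0<\bar L\le\alpha$. On this set the main terms cancel up to $O(\delta)$, since by \eqref{hh}
$$
p\,\partial_\g h-\sgn(p)\,\bar G=-\sgn(p)\,(h-|p|)\,\partial_\g h\,.
$$
As $\delta\le\mu\le\beta^*$, we get
$$
\big|(h-|p|)'\big|\le A\big(1+|\partial_\g h|\big)\beta^*+A\mu|\nabla_yh|\,.
$$
The right side does not depend on $p$. For fixed $(y,\g)$, the values of $p$ in question form a set of length at most $2\delta$, which compensates the factor $1/\delta$. By \eqref{liou2} and Lemmas~\ref{varh} and~\ref{slice}, the contribution to \eqref{flux} is at most
$$
A\int_{|\bar L|\le\alpha}\beta^*dy+A\mu\int|\nabla_yh|\,dy\,d\g\le A\mu\alpha+A\mu\sqrt\alpha\le A\mu\sqrt\alpha\,.
$$
The derivatives of the other two factors contribute at most
$$
A\mu\big(1+\delta^{-1}\ind{|\bar L|\le2\delta}\big)\,\ind{|p|\le C\sqrt\alpha}
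$$
to $|\chi'_\delta|$. By \eqref{liou2} and Lemma~\ref{slice}, this too gives at most $A\mu\sqrt\alpha$. So \eqref{flux} holds.

\subsection{Conclusion of the proof of Part I}

Call an initial datum {\sl captured} in the chart if, at some time $\theta\le\theta_*$, its orbit satisfies $y\in Q$, $\bar L>0$ and $|p|<h$. At that time $\chi_\delta=1$ for all small $\delta$. Hence
$$
\liminf_{\delta\to0}\Big(\chi_\delta\big|_{\theta=0}+\int_0^{\theta_*}|\chi_\delta'|\,d\theta\Big)\ge1\,.
$$
The data with $\chi_\delta|_{\theta=0}\ne0$ have $|x|\le C\mu\sqrt\alpha$, so their measure is at most $A\mu\sqrt\alpha$. By \eqref{flux} and Fatou's lemma, the captured data have measure at most $A\mu\sqrt\alpha$. Let $\cC_k$ be their union over all charts. Then \eqref{capt} holds.

Take an orbit starting outside $\cC_k$ and a time $\theta\le\theta_*$ with $L\ge\sqrt\mu$. If $|p|>P$, then $w\le v\le p^2/4$. If $|p|\le P$, the point lies in some chart with $y\in Q$, and $\bar L\ge L-A\mu>0$. Therefore $\bar w=h^2/2\le p^2/2$. Since $|w-\bar w|\le A\mu|p|$, we obtain \eqref{free}. \qed

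\section{Proof of Part II of the Passage Theorem}\label{sec6}

If $\lambda\ge1$ we take $Y=W_k$. So let $A_0\sqrt\mu\le\lambda\le1$. None of the quantities $A$ below depends on $A_0$. We choose $A_0$ so large that each of them satisfies
\begin{equation}\label{room}
A\sqrt\mu\le\lambda\,,\qquad A\mu\le\lambda^2/2\,.
\end{equation}

\subsubsection*{Time intervals with positive torque}

The set of $(\tau,I_0,u,s)\in[0,T]\times B\times\R^m\times\R$ such that
$$
|u|^2+s^2=1\,,\qquad u\cdot(D\omega\,F)\big(J(\tau,I_0)\big)\ge s
$$
is compact and semianalytic. By Gabrielov's theorem \cite[Theorem~3.14]{BM}, the fibres of a compact semianalytic set under a coordinate projection have a uniformly bounded number of connected components. Taking $(u,s)$ proportional to $(k,2\lambda)$, we see that
$$
\mathcal T:=\{\theta\in[0,\theta_*]:\ L(J(\theta))\ge2\lambda\}
$$
is a union of at most $N_0$ intervals, where $N_0$ does not depend on $k$, $\lambda$, $\e$ or the initial datum. Up to time $\theta_*$ we have $|L(\tilde I)-L(J)|\le A\sqrt\mu\le\lambda$. Hence, along the orbit,
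\begin{equation}\label{windows}
L\ge\lambda\ \text{ on }\mathcal T\,,\qquad L\le3\lambda\ \text{ on }[0,\theta_*]\setminus\mathcal T\,.
\end{equation}

\subsubsection*{A bounded Lyapunov function}

Let $E:=p^2/2-v$ be the energy of the pendulum without torque. By \eqref{pend} and Lemma~\ref{depth}(i), along every orbit and for almost every $\theta$,
\begin{equation}\label{Edot}
E'=Lp+O(\mu)+O\big(A\beta\,(|p|+\sqrt v)\big)\,.
\end{equation}

Take an initial datum outside $\cC_k$ and a time $\theta\in\mathcal T$. Part I has two consequences. First, by Lemma~\ref{depth}(ii), $E\ge-2\pi L-A\mu|p|$. Since $|p|\le P$ when $E\le0$, the orbit lies in the region
$$
\mathcal R:=\{L\ge\lambda\,,\ E\ge-7L\}\,.
$$
Second, if $|p|\le\mu$, then $w\le A\mu^2$, and Lemma~\ref{depth}(iv) gives $G\ge-A\mu$. Thus
\begin{equation}\label{turn}
|p|\le\mu\quad\Longrightarrow\quad p'\ge-A\beta\,.
\end{equation}

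On $\mathcal R$ define
$$
Z:=7+\frac EL\quad\text{if }E\le0\,,\qquad Z:=7+\int_0^E\frac{ds}{(1+s)\sqrt{s+\lambda^2}}\quad\text{if }E>0\,.
$$
Then $0\le Z\le7+\pi<11$. Let $Z_E$ be the derivative with respect to $E$. It equals $1/L$ for $E\le0$ and $(1+E)^{-1}(E+\lambda^2)^{-1/2}$ for $E>0$, so $0<Z_E\le1/\lambda$. Set
$$
\Gamma:=Z_E\,\big(|p|+\sqrt L\,\ind{E\le0}\big)\quad\text{on }\mathcal R\,,\qquad\Gamma:=0\quad\text{elsewhere}\,.
$$
On $\mathcal R$ we have $\sqrt v\le|p|+\sqrt{7L}\,\ind{E\le0}$. For $E\le0$ we also have $|EL'/L^2|\le A\mu Z_E$. Therefore \eqref{Edot} gives, almost everywhere\footnote{At almost every time at which $E=0$ one has $E'=0$, so the corner of $Z$ causes no difficulty.} on $\mathcal T$,
\begin{equation}\label{Zdot}
Z'=Z_E\big(Lp+O(A\mu)\big)+O(A\beta\Gamma)\,.
\end{equation}

The Lyapunov function is $SZ$, where $S:=\max\{-1,\min\{p/\mu,1\}\}$ is a Lipschitz version of the sign of $p$. Consider the main term of its derivative,
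$$X:=S\,Z_E\big(Lp+O(A\mu)\big)\,.$$

If $|p|\ge\lambda$, then $S=\sgn p$ and $L|p|\ge\lambda^2$, so $X\ge Z_EL|p|/2$ by \eqref{room}. For $E\le0$ this equals $|p|/2\ge\lambda/2$. For $E>0$ we have $E+\lambda^2\le\frac32p^2$ and $1+E\le1+p^2$. In both cases $X\ge\lambda/(3(1+p^2))$.

If $|p|<\lambda$, then $Sp\ge0$ gives $X\ge-A\mu/\lambda\ge-\lambda/2$.

Finally, $S'Z\ge-A\mu^{-1}\beta\,\ind{|p|\le\mu}$ by \eqref{turn}. Altogether, almost everywhere on $\mathcal T$,
\begin{equation}\label{lyap}
\frac{\lambda}{3(1+p^2)}\le(SZ)'+\lambda\,\ind{|p|<\lambda}+A\beta\Big(\frac{\ind{|p|\le\mu}}{\mu}+\Gamma\Big)\,.
\end{equation}
Integrate over the intervals of $\mathcal T$, and use \eqref{windows} for the remaining times. We get $W_k\le66N_0/\lambda+Y$ outside $\cC_k$, where
\begin{equation}\label{Ydef}
Y:=\int_0^{\theta_*}\bigg[\frac{\ind{|L|\le3\lambda}}{1+p^2}+3\cdot\ind{|p|<\lambda}+\frac{A\beta}{\lambda}\Big(\frac{\ind{|p|\le\mu}}{\mu}+\Gamma\Big)\bigg]d\theta\,.
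\end{equation}

\subsubsection*{The integral of the remainder}

We use \eqref{liou}. By \eqref{i2} and \eqref{m1}, the first two terms of \eqref{Ydef} contribute at most $A\lambda$ to $\int Y$. By \eqref{i1} with $s=\mu^2$, we have $\cI[\mu^{-1}\beta\,\ind{|p|\le\mu}]\le A\mu$. Since $\mu/\lambda\le\lambda$, it only remains to prove
\begin{equation}\label{last}
\cI[\beta\Gamma]\le A\mu\,.
\end{equation}

Where $|p|>P$ we have $E\ge p^2/4$, hence $\Gamma\le8/(1+p^2)$, and \eqref{i2} applies.

The region $|p|\le P$ is covered by the charts. By \eqref{liou2} and Lemma~\ref{slice}, it suffices to show that
$$
\int_{-P}^P\Gamma\,dp\le C\qquad\text{for each fixed }(y,\g)\,.
$$
Let $E_0:=p^2/2-\bar v(y,\g)$. By \eqref{room}, both $|E-E_0|$ and $|L-\bar L|$ are at most $\lambda^2/2$.

Where $E>0$, we have $|E_0|\le E+\lambda^2$, so $\Gamma\le|p|\,|E_0|^{-1/2}$. Since $dE_0=p\,dp$, this function has bounded integral over $[-P,P]$.

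At points of $\mathcal R$ with $E\le0$, we have $L/2\le\bar L\le2L$ and $|E_0|\le16\bar L$, and so $\Gamma\le C(|p|+\sqrt{\bar L})/\bar L$. The set $\{p:|E_0|\le16\bar L\}$ has length at most $C\sqrt{\bar L}$, and the integral of $|p|$ over it is at most $64\bar L$. So this part has bounded integral too.

This proves \eqref{last}, and with it Theorem~\ref{passage}. \qed

\section{Proof of the Main Theorem}\label{sec7}

\subsection{Application of the Passage Theorem: the upper bound}

Write $\rho=\mu R$. We must show that $\meas\cE(\e,\rho)\le C(R^{-2}+\mu)$. This is trivial for $R\le4C_1$, with $C_1$ as in Lemma~\ref{reduction}. Since $\cE(\e,\rho)$ decreases as $\rho$ grows, we may assume $4C_1\le R\le\mu^{-1/2}$.

For each $k\in\cG_K$, apply Theorem~\ref{passage} with $\lambda_k:=C_2A_0/R$, where $C_2\ge1$. Note that $\lambda_k\ge A_0\sqrt\mu$. Call $Y_k$ the resulting function. Fix $C_2$ so large that, with $C$ as in \eqref{weak},
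$$
C_1\sum_{k\in\cG_K}|k|^2e^{-\sigma|k|}\frac C{\lambda_k}\le\frac R4\,.
$$
Let $\cC:=\bigcup_{k\in\cG_K}\cC_k$ and $\mathcal Y:=\sum_{k\in\cG_K}|k|^2e^{-\sigma|k|}Y_k$. The quantities $A$ are polynomial in $|k|$, so \eqref{capt} and \eqref{weak} give
$$
\meas\cC\le C\mu\,,\qquad\int\mathcal Y\le C/R\,.
$$
Since $\rho\le\sqrt\mu$, an orbit starting in $\cE(\e,\rho)$ reaches the distance $\rho$ from $J$ no later than $\theta_*$. If it starts outside $\cC$, Lemma~\ref{reduction} gives $R\le R/2+C_1\mathcal Y$. By Chebyshev's inequality, this happens on a set of measure at most $C/R^2$. So \eqref{upper} holds.

\subsection{Orbits near a tangency: the lower bound}

Let $k$ and $I_*$ be as in (T). Constants may now depend on $k$, and orbits are no longer stopped at $\theta_*$.

At $I_*$ we have $\nabla x\ne0$, because $d_k\ne0$. We also have $F\cdot\nabla x=0$ and, averaging (T) over $\g$, $F\cdot\nabla L>0$. Hence $\nabla x$ and $\nabla L$ are independent there. Let $B_j$ be the ball of radius $jr_*$ about $I_*$. Choose $r_*$ so small that $B_3\subset B$, that $(x,L)$ are part of a coordinate system on $B_3$, and that on $B_3$
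\begin{equation}\label{local}
\nabla L\cdot f^k\ge c\,,\qquad{\bf e}\cdot d_k\ge c
\end{equation}
for some unit vector ${\bf e}$. Choose $\tau_0\le T$ so that neither $\tilde I$ nor $J$ moves by more than $r_*/2$ in a time $\tau_0/\mu$. Let $\mathcal O\subset B\times\T^m$ be the set of data with $\tilde I(0)\in B_2$. By \eqref{jac}, for $u\ge0$ and $0<\tau\le\tau_0$,
\begin{equation}\label{twoside}
c\,\frac\tau\mu\int_{B_1\times\T^m}u\ \le\ \int_{\mathcal O}\int_0^{\tau/\mu}u\,d\theta\ \le\ C\,\frac\tau\mu\int_{B_3\times\T^m}u\,.
\end{equation}

\subsubsection*{Slow passages}

\begin{lemma}\label{slow}
There are $C_3,c_3,\lambda_0>0$ such that
$$\meas\cE(\e,c_3\mu/\lambda)\ge c\lambda^2\qquad\text{for}\quad C_3\sqrt\mu\le\lambda\le\lambda_0\,.$$
\end{lemma}
\proof
Let $P_1\ge P$ be a large constant, fixed in Steps 2 and 3. The constants $C_3$ and $\lambda_0$ are chosen after $P_1$. Let
$$
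\mathcal S:=\{p>0\,,\ \ 3P_1^2<E<4P_1^2\,,\ \ 4\lambda\le L\le5\lambda\}\,,
$$
and let $\Theta$ be the time that an orbit from $\mathcal O$ spends in $\mathcal S$ during $[0,\tau_0/\mu]$.

\nl
{\sl Step 1: many orbits visit $\mathcal S$.}
Since $0\le v\le P_1^2/4$, the condition on $E$ holds whenever $7P_1^2\le p^2<8P_1^2$. So $\mathcal S\cap(B_1\times\T^m)$ has measure at least $c\mu\lambda$, and \eqref{twoside} gives
\begin{equation}\label{Th1}
\int_{\mathcal O}\Theta\ge c\lambda\,.
\end{equation}
To bound $\Theta$ from above, take $\psi$ as in \eqref{ramp} and a small constant $c_1\le1$, and set
$$
\chi:=\psi\Big(\frac E{P_1^2}-2\Big)\,\psi\Big(\frac L{\lambda+c_1x}\Big)\quad\text{for }p>0\,,\qquad\chi:=0\quad\text{for }p\le0\,.
$$
This function is Lipschitz along orbits, because its first factor vanishes near $p=0$. The second factor vanishes for $L\le0$ and equals $1$ on $\mathcal S$. So, by \eqref{Edot}, the derivative of the first factor contributes at least $c\lambda{\bf 1}_{\mathcal S}-C\beta\,\ind{|p|\le4P_1}$ to $\chi'$.

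By \eqref{nf} and \eqref{local}, $L'\ge\mu(c-C\beta)$, while $|x'|\le C\mu$. Hence, if $c_1$ is small, wherever $x>0$ and $1\le L/(\lambda+c_1x)\le2$,
$$
\Big(\frac L{\lambda+c_1x}\Big)'\ge\frac{L'-2c_1|x'|}{\lambda+c_1x}\ge-\frac{C\mu\beta}{\lambda+x}\,.
$$
Since $0\le\chi\le1$, integration gives
\begin{equation}\label{Th2}
\Theta\le\frac C\lambda(1+Y)\,,\qquad
Y:=\int_0^{\tau_0/\mu}\beta\Big(\ind{|p|\le4P_1}+\frac{\mu\,\ind{x>0,\ |L|\le2(\lambda+x)}}{\lambda+x}\Big)d\theta\,.
\end{equation}
We have $\int_{\mathcal O}Y\le C\mu$, by \eqref{twoside} and \eqref{i1}. Indeed, the first term contributes at most $C\mu$. In the second, the region $s\le\lambda+x\le2s$ contributes at most $Cs^{-1}\mu s^2$, and we sum over $s=2^j\lambda\le C$.

Let $\mathcal O_\lambda:=\{\Theta>0,\ Y\le1\}$. By \eqref{Th1} and \eqref{Th2},
$$
c\lambda\le\frac{C}\lambda\meas\mathcal O_\lambda+\frac{C}\lambda\int_{\mathcal O}Y\,.
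$$
For $C_3$ large, this yields $\meas\mathcal O_\lambda\ge c\lambda^2$.

\nl
{\sl Step 2: these orbits stay near the resonance for a time $1/\lambda$.}
Take an orbit from $\mathcal O_\lambda$. Choose an interval $[\theta_1,\theta_2]\subset[0,\tau_0/\mu]$ of length $1/\lambda$ that contains a time at which the orbit is in $\mathcal S$. On this interval $|L|\le5\lambda+C\mu/\lambda\le6\lambda$. As long as $|p|\le4P_1$, \eqref{Edot} and $Y\le1$ show that $E$ changes by at most $CP_1$, with $C$ independent of $P_1$. For large $P_1$ this is less than $P_1^2$. By continuity, on the whole interval,
$$
2P_1^2\le E\le5P_1^2\,,\qquad2P_1\le p<4P_1\,.
$$

\nl
{\sl Step 3: during this time they drift.}
Let $q_1(I,\g)$ be the primitive of $f^k-F$ in $\g$ with zero mean. By \eqref{dk} and Parseval's formula, the mean of $q_1G$ over $\g$ is $d_k$. Let $q_2$ be the primitive of $q_1G-d_k$ with zero mean. For $p\ge1$, \eqref{pend} gives
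$$
\Big(\frac{q_1}p\Big)'=f^k-F-\frac{q_1G}{p^2}+O(\beta)\,,\qquad
\Big(\frac{q_2}{p^3}\Big)'=\frac{q_1G-d_k}{p^2}+O(p^{-4}+\beta)\,,
$$
with constants independent of $P_1$. Together with \eqref{nf}, this gives
$$
\frac{\tilde I'}\mu-F(\tilde I)=\frac{d_k}{p^2}+\Big(\frac{q_1}p+\frac{q_2}{p^3}\Big)'+O(p^{-4}+\beta)\,.
$$
Fix $P_1$ so large that, for $p\ge2P_1$, the term $O(p^{-4})$ is less than half of ${\bf e}\cdot d_k/p^2$. Integrating and using $Y\le1$, we find
$$
{\bf e}\cdot\Big(\tilde I(\theta_2)-\tilde I(\theta_1)-\mu\int_{\theta_1}^{\theta_2}F(\tilde I)\,d\theta\Big)\ge\mu\Big(\frac c\lambda-C\Big)\,.
$$
The same expression vanishes when $\tilde I$ is replaced by $J$. So the left side is at most $C\max|\tilde I-J|\le C\max|I-J|+C\mu$. If $\lambda_0$ is small, it follows that $\max|I-J|\ge c_3\mu/\lambda$.
\qed

\subsubsection*{Trapped orbits}

\begin{lemma}\label{trapped}
There is $\rho_1\in(0,\rho_0]$ such that $\meas\cE(\e,\rho_1)\ge c\mu$.
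\end{lemma}
\proof
The function $G(I_*,\cdot)$ has zero mean. It is not identically zero, because $d_k(I_*)\ne0$. So a primitive of $-G(I_*,\cdot)$ is periodic, with oscillation $4\varsigma>0$. Let $\g_0$ be a maximum point of this primitive and $\g_1\in(\g_0,\g_0+2\pi)$ a minimum point. For $\g\in[\g_0,\g_0+2\pi]$ set
$$
U(I,\g):=-\int_{\g_1}^\g G(I,u)\,du\,,\qquad H:=p^2/2+U\,.
$$
After shrinking $r_*$ and $\tau_0$, we may assume $|U(I,\g)-U(I_*,\g)|\le\varsigma/2$ for $I\in B_3$. As long as $H\le2\varsigma$, the angle $\g$ cannot reach the ends of its interval, $p^2\le5\varsigma$, and $|H'|\le C\beta$ by \eqref{pend}.

The data that satisfy $\tilde I\in B_1$, $L\ge0$ and $H\le\varsigma$ at $\theta=0$ form a set of measure at least $c\mu$. By \eqref{twoside} and \eqref{i1},
$$
\int_{\mathcal O}\int_0^{\tau_1/\mu}\beta\,\ind{p^2\le5\varsigma}\,d\theta\le C\tau_1\mu\,.
$$
Fix $\tau_1\le\tau_0$ small. By Chebyshev's inequality, for at least half of these data $H$ stays below $2\varsigma$ until $\theta=\tau_1/\mu$. At that time $|x(I)|\le C\mu$.

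For the averaged solution, $dx(J)/d\tau=L(J)$ and $d^2x(J)/d\tau^2=F\cdot\nabla L\ge c$. Initially $x(J)\ge-C\mu$ and $L(J)\ge-C\mu$. So $x(J)\ge c\tau_1^2/2-C\mu$ at $\tau=\tau_1$. Hence $|I-J|$ is at least a positive constant at that time.
\qed

\subsubsection*{Conclusion}

Let $\mu\le\rho\le\rho_1$. Lemma~\ref{trapped} gives $\meas\cE(\e,\rho)\ge c\mu$. Set $\lambda:=\min\{c_3,\lambda_0\}\,\mu/\rho$, so that $\lambda\le\lambda_0$ and $c_3\mu/\lambda\ge\rho$. If $\lambda\ge C_3\sqrt\mu$, Lemma~\ref{slow} also gives $\meas\cE(\e,\rho)\ge c\mu^2/\rho^2$. If not, then $\mu^2/\rho^2\le C\mu$. In both cases \eqref{lower} follows, and Theorem~\ref{main} is proved. \qed

\appendix

\section{Genericity of the non--degeneracy conditions}\label{appA}

We prove Proposition~\ref{generic}. The cut--off of Remark~\ref{conv} is not used here. It suffices to treat one compact set $\cK\subset D$, and parameters in a fixed ball. Let $N=|k|$ for the maps that involve only $k$, and $N=|k|+|l|$ for the others. In this appendix $A$ stands for $CN^b$.

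We use two elementary facts. First, the Gram determinant of independent integer vectors $k,l$ is at least $1$, so
\begin{equation}\label{wedge}
\xi_1k+\xi_2l\ \text{ has Euclidean length at least }1/N\quad\text{for all unit }\xi\in\R^2\,.
\end{equation}
Second, suppose that an affine map from the parameters to $\R^j$ has a linear part with a right inverse of norm at most $A$. Then the preimage of a ball of radius $A\delta$ has measure at most $A\delta^j$ within our ball of parameters.

Fix maximal $\delta$--separated subsets of $\cK$ and of the unit sphere of $\R^d$. If one of our maps $\Phi$, with $d$ components, is not $\delta$--regular, then there are points $I$ and $\xi$ of these two nets with
\begin{equation}\label{net}
|\Phi(I)|+|\nabla(\xi\cdot\Phi)(I)|\le A\delta\,.
\end{equation}
We show that, for $\delta\le1/A$, this happens for a set of parameters of measure at most $A\delta$. Now take $\delta=cN^{-a}$ with $a$ large, sum over $k$ and $l$, and let $c\to0$. This proves (N1), respectively (N2), almost everywhere.

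\nl
$\bullet$ {\sl Proof of} (i).
Let $\Phi$ be $x_k$ or $(x_k,x_l)$. There are at most $C\delta^{-n-d+1}$ pairs $(I,\xi)$. The value and the derivative of $\varpi$ at $I$ can be prescribed freely. So, by \eqref{wedge}, the second fact applies to $\varpi\mapsto(\Phi(I),\nabla(\xi\cdot\Phi)(I))\in\R^{d+n}$. Each pair thus excludes a measure $A\delta^{d+n}$, and the total is at most $A\delta$.

At a given point, the $m\times(n+1)$ matrix formed by $\omega+\varpi$ and its partial derivatives has full rank for almost every $\varpi$. This gives (R) when $m\ge3$. For a submersion, (N1) follows from \eqref{wedge}, and (R) is clear when $m\ge3$.

\nl
$\bullet$ {\sl Proof of} (ii).
The parameter $\zeta$ does not affect $L_k$. Let $\Phi=(\Phi^0,L_k)$, where $\Phi^0$ is $x_k$ or $(x_k,x_l)$. Apply \eqref{m1} or \eqref{m3}, which only need (N1), on a neighborhood of $\cK$. It follows that at most $A\delta^{d-1-n}$ net points satisfy $|\Phi^0|\le A\delta$. So at most $A\delta^{-n}$ pairs $(I,\xi)$ have to be considered.

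If \eqref{net} holds and $\delta\le1/A$ with $A$ large enough, then (N1) forces $|\nabla x_k(I)|\ge1/A$ and $|\xi_d|\ge1/A$. Hence $(L_k(I),\nabla L_k(I))$ lies in a ball of radius $A\delta$ whose center does not depend on $\eta$.

Let $z=\nabla x_k(I)$, $s\in\R$ and $u\in\R^n$. Adding to $F$ the affine field $\hat I\mapsto(s+u\cdot(\hat I-I))z$ changes $(L_k(I),\nabla L_k(I))$ by
$$
\big(s|z|^2,\ \ |z|^2u+s\,D^2x_k(I)z\big)\,.
$$
So the second fact applies with $j=n+1$. The total measure excluded is at most $A\delta^{-n}\delta^{n+1}=A\delta$.

\nl
$\bullet$ {\sl Proof of} (iii).
In (T) the gradients of $x_k$ and $L_k$ are independent, as noted in \S\ref{sec7}. So (T) is an open condition on the parameters, and Fubini's theorem may be used.

Let $I_0$ be the point in (R). Write $F$ for the average of $f^{\eta,\zeta}$, and set $\nu:=D\omega\,F$. For almost every value $\eta(I_0)$ we have $F(I_0)\ne0$; fix such a value. In the span appearing in (R), choose a unit vector $u$ orthogonal to $\omega(I_0)$ and $\nu(I_0)$. Then $\nabla(u\cdot\omega)(I_0)\ne0$. At $I_0$, the number
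$$
F\cdot\nabla(u\cdot\nu)=u\cdot D^2\omega(F,F)+\nabla(u\cdot\omega)\cdot(DF\,F)
$$
is a non--constant affine function of $D\eta$. Fix $D\eta$ outside the null set where it vanishes, and choose the sign of $u$ so that it is positive. Since $F\cdot\nabla(u\cdot\omega)=0$ at $I_0$, the gradients of $u\cdot\omega$ and $u\cdot\nu$ are independent there.

Take $k\in\cG$ with $|k|\to\infty$ and with direction tending to $u$. By the implicit function theorem, there are points $I_*\to I_0$ with $x_k(I_*)=L_k(I_*)=0$. Moreover $f^k\to F$, uniformly near $I_0$ and for bounded $\zeta$. So, for some fixed large $k$, the inequality in (T) holds for all $\zeta$ in our ball.

Let $z=\nabla x_k(I_*)\ne0$. The vector $d_k(I_*)$ is a polynomial in $({\rm Re}\,\zeta,{\rm Im}\,\zeta)$, and its quadratic part is a non--zero multiple of ${\rm Im}\big((z\cdot\bar\zeta)\zeta\big)$. This does not vanish at $\zeta=z+\ii z_1$ if $z_1\ne0$ is orthogonal to $z$, and such a $z_1$ exists because $n\ge2$. Hence $d_k(I_*)\ne0$ for almost every $\zeta$. \qed

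\section{Proof of the Normal Form Lemma~\ref{NF}}\label{appB}

For a constant $M\ge1$ let
$$
a_1(p):=\frac{\ii p}{M^2+p^2}\,,\qquad a_2(p):=\frac1{M^2+p^2}\,,
$$
so that
\begin{equation}\label{aa}
\ii p\,a_1=-1+M^2a_2\,,\qquad\ii p\,a_2=a_1\,.
\end{equation}
Define $\tilde I:=I+\mu u_1$ and $\tilde\f:=\f+u_2$, where $u_1$ and $u_2$ are the real--valued functions
$$
u_1:=\sum_{l\notin\Lambda}a_1(p_l)\,f_l\,e^{\ii l\cdot\f}\,,\qquad
u_2:=\sum_{l\notin\Lambda}a_2(p_l)\,D\omega\,f_l\,e^{\ii l\cdot\f}\,.
$$
In the variables $(I/\mu,\f)$, this map is the identity plus $(u_1,u_2)$. By \eqref{decay}, the first derivatives of $u_1$ and $u_2$ in these variables are at most $C/M$, with $C$ independent of $M$, $\Lambda$ and $\e$. Fix $M$ large. Then $\Psi_\Lambda$ is a diffeomorphism with Jacobian in $[1/2,2]$, and $|\tilde I-I|\le C\mu$.

Along a solution,
$$
I'=\mu f+O(\mu^3)\,,\qquad p_l'=O(|l|)\,,\qquad(l\cdot\f)'=p_l+O(\mu|l|)\,.
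$$
The function $a_1$ is bounded, while $a_2$, $da_1/dp$ and $da_2/dp$ are $O(1/(1+p^2))$. Let
$$
\beta^\flat:=\mu+\sum_{l\notin\Lambda}\frac{e^{-2\sigma|l|}}{1+p_l(I)^2}\,.
$$
Differentiating term by term and using \eqref{aa}, we get
$$
u_1'=-(f-f^\Lambda)+O(\beta^\flat)\,,\qquad u_2'=D\omega\,u_1+O(\beta^\flat)\,,\qquad u_2=O(\beta^\flat)\,.
$$
Therefore
\begin{align*}
\tilde I'&=\mu f^\Lambda(I,\f)+O(\mu\beta^\flat)=\mu f^\Lambda(\tilde I,\tilde\f)+O(\mu\beta^\flat)\,,\\
\tilde\f'&=\omega(I)/\mu+D\omega(I)u_1+O(\beta^\flat)=\omega(\tilde I)/\mu+O(\beta^\flat)\,.
\end{align*}
Finally, $|p_l(\tilde I)-p_l(I)|\le C|l|$, so \eqref{peetre} gives $\beta^\flat\le C\beta_\Lambda(\tilde I)$. \qed

\section{Square roots of semiconvex functions}\label{appC}

The following lemma is a variant, for semiconvex functions, of an estimate of Colombini, Jannelli and Spagnolo \cite{CJS} on roots of smooth non--negative functions.

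\begin{lemma}\label{variation}
Let $w\ge0$ be continuous on a compact interval, and suppose that $w(t)+Mt^2/2$ is convex for some $M\ge0$. Then the total variation of $\sqrt w$ is at most
$$
\sqrt{M/2}\ \meas\{w>0\}+2\sqrt{\max w}\,.
$$
\end{lemma}
\proof
Take points $t_0<\dots<t_N$ and consider $\sum_i|\sqrt{w(t_i)}-\sqrt{w(t_{i-1})}|$. After deleting points that do not affect this sum, we may assume that the $t_i$ are alternately strict peaks and strict valleys of the sequence $w(t_i)$. Move each peak $t_i$ with $0<i<N$ to a maximum point of $w$ on $[t_{i-1},t_{i+1}]$. This point is interior, and the sum does not decrease.

At an interior maximum $t$, any supporting line of the convex function $s\mapsto w(s)+M(s-t)^2/2$ must be horizontal. So $w(s)\ge w(t)-M(s-t)^2/2$ for all $s$, and hence
$$
\sqrt{w(t)}-\sqrt{w(s)}\le\sqrt{M/2}\,|s-t|\,.
$$
Apply this with $t=t_i$. For $s$ take the first zero of $w$ on the way to the valley $t_{i\pm1}$, or the valley itself if there is no zero. The corresponding term of the sum is then at most $\sqrt{M/2}$ times the measure of $\{w>0\}$ between $t_i$ and $t_{i\pm1}$. At most two terms remain, those whose peak is $t_0$ or $t_N$, and each is at most $\sqrt{\max w}$.
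\qed

\end{document}
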